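\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumerate}
\usepackage{fullpage}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Main theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\EE}{\mathbf E}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cX}{\mathcal X}
\newcommand{\HS}{\mathrm{HS}}

\title{A Caffarelli theorem for the sine-Gordon field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the optimal transport map from the Gaussian free field to the weakly coupled massive sine-Gordon model is bi-Lipschitz, uniformly in the ultraviolet and infrared cutoffs, in the whole subcritical range $\beta<8\pi$. On the continuum torus, the optimal coupling of the two fields is unique and is induced by a bi-Lipschitz homeomorphism of a space of distributions. The proof renormalizes the Monge-Amp\`ere equation by means of an effective action on path space, and controls the remainder by a dimension-free maximum principle.
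\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

\subsection{Summary}
Caffarelli's contraction theorem \cite{Caf} says that the optimal transport map from a Gaussian to a more log-concave measure is $1$-Lipschitz. Renormalization typically destroys log-concavity, which puts most quantum field theories beyond its reach. Shenfeld \cite{She} got around this by giving up optimality. He showed that Polchinski's renormalization group generates another map, the Langevin transport map, and that for the sine-Gordon model with $\beta<6\pi$ this map is Lipschitz uniformly in the cutoffs. This leaves the question of whether the \emph{optimal} map, the canonical way of writing an interacting field as a function of the free field, stays regular when the cutoffs are removed.

We show that it does, for the weakly coupled sine-Gordon model and every $\beta<8\pi$. The optimal map differs from the identity by a small Lipschitz map which gains derivatives. The estimate is strong enough to pass to the continuum, where it gives a Brenier theorem with regularity. For this model on the torus, it thus realizes by an optimal map the cutoff-free transport envisaged in \cite{She}.

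\subsection*{Organization}
The rest of Section \ref{sec:intro} sets up the problem and states the results. Section \ref{sec:flow} shows that an approximate solution of the Monge-Amp\`ere equation is close to the true one. Section \ref{sec:action} constructs an approximate solution for the sine-Gordon model and proves the main theorem. Section \ref{sec:cont} takes the continuum limit.

\subsection{The model}
Let $0<\epsilon\le1\le L$ with $L/\epsilon\in\mathbb N$, and let $\Lambda:=\epsilon\Z^2/L\Z^2$. We use the continuum normalization $\int dx:=\epsilon^2\sum_{x\in\Lambda}$, with the associated inner product $(\cdot,\cdot)$ and norms $\|\cdot\|_q$ on $\R^\Lambda$. Gradients and Hessians of functions on $\R^\Lambda$ refer to this inner product. Put $A:=-\Delta^\epsilon+1$, where $\Delta^\epsilon$ is the lattice Laplacian, and $\|\varphi\|_{H^s}:=\|A^{s/2}\varphi\|_2$. The free field and the interacting field are the probability measures
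\[
\gamma^{\epsilon,L}(d\varphi)\propto e^{-\frac12(\varphi,A\varphi)}d\varphi,\qquad
\nu^{\epsilon,L}(d\varphi)\propto e^{-V_0(\varphi)}\gamma^{\epsilon,L}(d\varphi).
\]
The \textbf{massive sine-Gordon model} with coupling $z\in\R$ is the case
\begin{equation}
\label{eq:SG}
V_0(\varphi)=2z\epsilon^{-\beta/4\pi}\int\cos\big(\sqrt\beta\varphi(x)\big)\,dx .
\end{equation}
A mass term $m^2$ is reduced to $1$ by rescaling space, which replaces $(\epsilon,L,z)$ by $(m\epsilon,mL,zm^{-2+\beta/4\pi})$.

\subsection{The optimal transport map}
By Brenier's theorem \cite{Bre}, exactly one coupling $(X,Y)$ of $\gamma^{\epsilon,L}$ and $\nu^{\epsilon,L}$ minimizes $\EE\|X-Y\|_2^2$. It has the form $Y=T^{\epsilon,L}(X)$, and the \emph{Brenier map} $T^{\epsilon,L}$ is the only gradient of a convex function that pushes $\gamma^{\epsilon,L}$ forward to $\nu^{\epsilon,L}$. We seek bounds on its derivative which depend on neither $\epsilon$ nor $L$.

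\subsection*{Related literature}
Caffarelli's theorem was extended to compactly supported perturbations by Colombo, Figalli \& Jhaveri \cite{CFJ}, and to log-Lipschitz perturbations by Gw\'o\'zd\'z \cite{Gwo}, who settled a conjecture of Fathi, Mikulincer \& Shenfeld \cite{FMS}. These results give nothing uniform for \eqref{eq:SG}: the Hessian of $V_0$ reaches $-2\beta|z|\epsilon^{-\beta/4\pi}$, and its Lipschitz constant is of order $|z|L\epsilon^{-\beta/4\pi}$. In infinite dimensions, optimal maps were constructed by Feyel \& \"Ust\"unel \cite{FU} for the Cameron-Martin cost, and by Kolesnikov \& Zaev \cite{KZ} for a class of stationary Gibbs measures. A link between optimal transport and exact renormalization was proposed by Cotler \& Rezchikov \cite{CR}. We know of no earlier cutoff-independent Lipschitz bound for the Brenier map of a field theory whose non-convexity diverges with the ultraviolet cutoff.

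The Langevin map is the one studied by Kim \& Milman \cite{KM}; Tanana \cite{Tan} showed that it need not be optimal. Its analysis in \cite{She} rests on the estimates of Bauerschmidt \& Bodineau \cite{BB}, who proved the log-Sobolev inequality for the sine-Gordon model when $\beta<6\pi$. Radu \cite{Rad} recently extended that inequality, and Hessian bounds along the Polchinski flow, to $\beta<8\pi$. For constructions of the continuum measure in this range see \cite{DH,Pel}. Our proof uses none of these results.

\subsection{The Monge-Amp\`ere equation and approximate solutions}
Write the inverse of $T^{\epsilon,L}$ as $\Id+\nabla u$. The change of variables formula says that
\begin{equation}
\label{eq:MA}
\cF(u):=\log\det(\Id+\nabla^2u)-(A\varphi,\nabla u)-\tfrac12(\nabla u,A\nabla u)+V_0
\end{equation}
is constant in $\varphi$. The next definition plays for the Brenier map the role that the multiscale Bakry-\'Emery criterion plays in \cite{She}.

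\begin{definition}
\label{def:approx}
Let $0<\theta<\frac12$ and $\delta>0$. A smooth function $\bar u:\R^\Lambda\to\R$ is a \emph{$(\theta,\delta)$-approximate solution} if $\nabla\bar u$ and $R:=\cF(\bar u)$ are bounded together with all their derivatives (by constants that may depend on $\epsilon$ and $L$), and if, at every $\varphi\in\R^\Lambda$,
\begin{gather}
\big|\nabla^k\bar u[A^\theta f_1,\dots,A^\theta f_k]\big|\le\delta\prod_{i=1}^k\|f_i\|_{q_i}
\quad\text{for } k=2,3,4,\quad q_i\in[1,\infty],\quad \sum_i\frac1{q_i}=1,\label{eq:A1}\\
\|\nabla R\|_\infty\le\delta,\qquad -\delta\Id\preceq\nabla^2R\preceq\delta\Id.\label{eq:A2}
\end{gather}
\end{definition}

\subsection{Results}

\begin{theorem*}
Let $0<\beta<8\pi$ and $0\le s<1-\frac{\beta}{8\pi}$. There are $z_0,C>0$, depending only on $\beta$ and $s$, such that the following holds for the sine-Gordon model whenever $|z|\le z_0$ and $\epsilon\le1\le L$. The Brenier map $T^{\epsilon,L}$ is a homeomorphism, and both $U=T^{\epsilon,L}-\Id$ and $U=(T^{\epsilon,L})^{-1}-\Id$ satisfy
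\begin{equation}
\label{eq:main}
\|U(\varphi)-U(\varphi')\|_{H^s}\le C|z|\,\|\varphi-\varphi'\|_{H^{-s}}\qquad\text{for all }\varphi,\varphi'\in\R^\Lambda.
\end{equation}
In particular, $(1-C|z|)\Id\preceq\nabla T^{\epsilon,L}\preceq(1+C|z|)\Id$ almost everywhere.
\end{theorem*}

It follows that every measure on the Wasserstein geodesic from the free to the interacting field is a $(1+C|z|)$-Lipschitz image of the free field. Hence the $\Psi$-Sobolev, $p$-Poincar\'e, isoperimetric and eigenvalue inequalities of \cite{She} hold along the entire geodesic. (At its endpoint they can also be derived from \cite{Rad}.)

For the continuum statement, fix $L$ and view lattice fields as trigonometric polynomials on the torus $\mathbb T_L^2:=\R^2/L\Z^2$. Let $\gamma^L$ be the free field with covariance $(-\Delta+1)^{-1}$. It lives on $H^{-s}=H^{-s}(\mathbb T_L^2)$ for every $s>0$, but not on $L^2$.

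\begin{theorem}{\textnormal{(Optimal transport in the continuum)}}
\label{thm:cont}
Let $0<\beta<8\pi$, $0<s<1-\frac\beta{8\pi}$, and let $|z|$ be small in terms of $\beta$ and $s$. The measures $(\nu^{\epsilon,L})_\epsilon$ are relatively compact on $H^{-s}$. For each limit point $\nu^L$ as $\epsilon\downarrow0$ there is a bi-Lipschitz homeomorphism $T$ of $H^{-s}$ which pushes $\gamma^L$ forward to $\nu^L$, and for which $T-\Id$ and $T^{-1}-\Id$ map $H^{-s}$ to $H^s$ and satisfy \eqref{eq:main}. Its cost is finite, and every coupling $(X,Y)$ of $\gamma^L$ and $\nu^L$ obeys
\begin{equation}
\label{eq:opt}
\EE\|X-Y\|_2^2\ge\EE\|X-T(X)\|_2^2+\tfrac12\EE\|Y-T(X)\|_2^2 .
\end{equation}
Thus $T$ induces the unique optimal coupling.
\end{theorem}

Note that the sine-Gordon field is not expected to have a density with respect to the free field once $\beta\ge4\pi$; singularity is proved for $4\pi\le\beta<6\pi$, with a different regularization, in \cite{GM}.

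The main theorem is obtained from two statements. The first holds for any smooth bounded potential $V_0$.

\begin{theorem}{\textnormal{(Stability)}}
\label{thm:stab}
For each $\theta\in(0,\frac12)$ there is $\delta_0>0$, independent of $\epsilon$, $L$ and $V_0$, with the following property. If $\bar u$ is a $(\theta,\delta)$-approximate solution with $\delta\le\delta_0$, then the Brenier map from $\nu^{\epsilon,L}$ to $\gamma^{\epsilon,L}$ is $\Id+\nabla\bar u+\nabla v$, where $v\in C^{1,1}$ and
\[
-2\delta A^{-1}\preceq\nabla^2v\preceq2\delta A^{-1}.
\]
\end{theorem}

\begin{theorem}{\textnormal{(Renormalization)}}
\label{thm:ren}
Let $0<\beta<8\pi$, $\kappa:=1-\frac\beta{8\pi}$ and $0\le s<\kappa$. There are $z_0,C>0$, depending only on $\beta$ and $s$, such that for $0<|z|\le z_0$ the sine-Gordon model has a $(\kappa/8,C|z|)$-approximate solution $\bar u$ with $\|A^{s/2}\nabla^2\bar u\,A^{s/2}\|_{2\to2}\le C|z|$ everywhere.
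\end{theorem}

\begin{remark}
Splitting an unknown into an explicit expansion and a smoother remainder is an idea of Da Prato \& Debussche \cite{DPD}, used for the sine-Gordon model in \cite{GM,Mey}. Our expansion is indexed by clusters of charges, as in \cite{BK,BB}. The obstacle at $\beta=6\pi$ is that small neutral clusters have a gradient which is not uniformly bounded, although their Hessian is; see \cite[Proposition 3.6]{BB} and the discussion in \cite{Rad}. Since \eqref{eq:MA} contains $\nabla u$, a power series for $u$ runs into this obstacle. We therefore expand an effective action $\Gamma$ of which $\bar u$ is a critical value. As in Wetterich's form of the exact renormalization group \cite{Wet}, the nonlinear part of the equation for $\Gamma$ involves only its Hessian.

The smallness of $z$ is used in both steps. We do not treat large couplings in a fixed volume, and we do not prove uniqueness of the limit $\nu^L$.
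\end{remark}

\section{The Monge-Amp\`ere flow}
\label{sec:flow}

\subsection{The heat kernel}
Write $\hat t:=\min(t,1)$, let $|y|$ be the distance to $0$ on the torus, and let $p_t$ denote both $e^{-tA}$ and its convolution kernel. For $\epsilon^2\le\rho\le1$ put
\[
\|f\|_{(\rho)}:=\int|f(y)|\Big(1+\frac{\min(|y|,1)^2}{\rho}\Big)dy .
\]
Then $\|f*g\|_{(\rho)}\le2\|f\|_{(\rho)}\|g\|_{(\rho)}$, and translations by $O(\sqrt\rho)$ change this norm by a bounded factor. We use the standard bounds
\begin{gather}
\|p_t\|_1=e^{-t},\qquad\|p_t\|_\infty\le C\hat t^{-1}e^{-t},\qquad p_t(0)\ge\frac{e^{-t}}{4\pi t}\big(1-e^{-\pi^2t/\epsilon^2}\big),\label{eq:heat1}\\
\|\partial_t^i\partial_x^jp_t\|_{(\rho)}\le C\hat t^{-i-j/2}e^{-t}\qquad\text{for }i+j\le2,\quad \hat t\le2\rho,\label{eq:heat2}
\end{gather}
where $\partial_x$ is any lattice difference quotient. Indeed, $e^tp_t$ is the periodization of a product of two one-dimensional random walk kernels, which are even, unimodal, of variance $2t$, and bounded by $C(t+\epsilon^2)^{-1/2}$. This gives the upper bounds in \eqref{eq:heat1} and, after summation by parts, \eqref{eq:heat2} for $i=0$, $j\le1$. The other cases follow from the semigroup property and $\partial_tp_t=-Ap_t$. The lower bound comes from the Fourier integral on $\epsilon\Z^2$, since the symbol of $-\Delta^\epsilon$ is at most $|k|^2$.

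Writing $A^{-a}$ as a multiple of $\int_0^\infty t^{a-1}p_t\,dt$, we get for $0\le a\le1$ and $1\le q\le q'\le\infty$
\begin{equation}
\label{eq:heat3}
\|A^ap_t\|_{q\to q}\le C\hat t^{-a}e^{-t},\qquad\|A^{-a}\|_{q\to q}\le1,\qquad\|A^{-a}\|_{q\to q'}\le C\ \text{ if }\tfrac1q-\tfrac1{q'}<a.
\end{equation}
None of these constants depends on $\epsilon$ or $L$.

\subsection{Trace estimates}
For the rest of this section $\bar u$ is a $(\theta,\delta)$-approximate solution, $C$ depends only on $\theta$, and $\delta$ is small in terms of $\theta$. Subscripts $f,w\in\R^\Lambda$ denote directional derivatives. Put
\[
B:=\nabla^2\bar u,\qquad\bar H:=(\Id+B)^{-1}.
\]
By \eqref{eq:heat3}, any of the factors $A^\theta$ in \eqref{eq:A1} may be omitted. In particular $\|B\|_{q\to q}\le\delta$ and $\|\bar H\|_{q\to q}\le2$ for all $q$. The first lemma turns \eqref{eq:A1} into bounds on trace and Hilbert-Schmidt norms that carry no factor of the dimension.

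\begin{lemma}
\label{lem:trace}
With $W:=\bar HA^{-1/2}$,
\[
\|W^*B_fW\|_{\mathrm{tr}}\le C\delta\|f\|_1,\qquad
\|W^*B_{ff}W\|_{\mathrm{tr}}\le C\delta\|f\|_2^2,\qquad
\|B_fW\|_{\HS}\le C\delta\|f\|_2 .
\]
\end{lemma}

\begin{proof}
Let $Z:=A^{-\theta}W$. Passing through $L^q$ with $1/\theta<q<\infty$, \eqref{eq:heat3} gives $\|Z\|_{2\to\infty}\le C$. Hence $\sum_i(Zg_i)(x)^2\le C^2$ for every $x\in\Lambda$ and every orthonormal basis $(g_i)$. Suppose an operator $O$ satisfies $|(A^\theta g,OA^\theta g')|\le c\|g\|_\infty\|g'\|_\infty$ for all $g,g'$. Grothendieck's inequality \cite{Pis} states that then, with a universal $K_G$ and for any finite families $(b_i),(b_i')$,
\[
\Big|\sum_i(A^\theta b_i,OA^\theta b_i')\Big|\le K_G\,c\,\Big\|\sum_ib_i^2\Big\|_\infty^{1/2}\Big\|\sum_ib_i'^2\Big\|_\infty^{1/2}.
\]
Take $b_i=Zg_i$ and $b_i'=Zg_i'$, where $(g_i),(g_i')$ are the singular vectors of $W^*OW$. This yields $\|W^*OW\|_{\mathrm{tr}}\le Cc$. By \eqref{eq:A1} we may take $O=B_f$ with $c=\delta\|f\|_1$, $O=B_{ff}$ with $c=\delta\|f\|_2^2$, and $O=B_f^2$ with $c=\delta^2\|f\|_2^2$. Finally, $\|W^*B_f^2W\|_{\mathrm{tr}}=\|B_fW\|_{\HS}^2$.
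\end{proof}

\subsection{The maximum principle}
We reach the true solution along the parabolic Monge-Amp\`ere flow (see \cite{Ber,DKPS}) started at $\bar u$. That is, we solve $\partial_tv=\cF(\bar u+v)$ with $v(0)=0$, or explicitly
\begin{equation}
\label{eq:flow}
\partial_tv=R+\log\frac{\det(\Id+B+\nabla^2v)}{\det(\Id+B)}-\big(A(\varphi+\nabla\bar u),\nabla v\big)-\tfrac12(\nabla v,A\nabla v).
\end{equation}
The substitution $\varphi=e^{tA}\xi$ removes the only unbounded coefficient. What remains is a concave equation in finitely many variables, with smooth bounded coefficients on bounded time intervals, which is uniformly parabolic while $\|\nabla^2v\|_{2\to2}\le\frac14$. By short-time existence in H\"older spaces \cite[Chapter 8]{Lun} and the interior Evans-Krylov and Schauder estimates \cite[Chapters IV and XIV]{Lie}, \eqref{eq:flow} has a smooth solution with bounded spatial derivatives of all orders, and this solution continues as long as $\nabla v$ stays bounded and $\|\nabla^2v\|_{2\to2}\le\frac14$. We use these facts only qualitatively. Set
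\[
Y:=\nabla v,\quad M:=\nabla^2v,\quad H:=(\Id+B+M)^{-1},\quad
\cL:=\Tr(H\nabla^2)-\big(A(\varphi+\nabla\bar u+Y),\nabla\big).
\]

\begin{lemma}
\label{lem:boot}
If $\pm M\preceq4\delta A^{-1}$ on $[0,t_1]\times\R^\Lambda$, then $\|A^{1-\theta}Y\|_\infty\le C\delta$ and $\pm M\preceq2\delta A^{-1}$ there.
\end{lemma}

\begin{proof}
We have $\frac12\Id\preceq H\preceq2\Id$ and $\|A^{1/2}MA^{1/2}\|_{2\to2}\le4\delta$. The resolvent identities $H-\bar H=-\bar H(M-MHM)\bar H$ and $H=\bar H(\Id-MH)$ therefore give
\begin{equation}
\label{eq:res}
H-\bar H=WEW^*,\qquad HA^{-1/2}=WE',\qquad\|E\|_{2\to2}\le C\delta,\quad\|E'\|_{2\to2}\le2.
\end{equation}

\emph{Step 1: the gradient.} Differentiating \eqref{eq:flow} once, $(\partial_t-\cL+A)Y=\Sigma$, where
\[
(\Sigma,f)=R_f+\Tr\big((H-\bar H)B_f\big)-(Bf,AY).
\]
Let $y$ be the supremum of $\|A^{1-\theta}Y\|_\infty$ over $[0,t_1]\times\R^\Lambda$. By \eqref{eq:A1}, \eqref{eq:A2}, \eqref{eq:res} and Lemma \ref{lem:trace}, $\|\Sigma\|_\infty\le\delta(1+C\delta+y)$. For fixed $t_0\le t_1$ and $x\in\Lambda$, the bounded function $(A^{1-\theta}p_{t_0-t}Y)(x)$ vanishes at $t=0$, and $\partial_t-\cL$ maps it to $(A^{1-\theta}p_{t_0-t}\Sigma)(x)$. The drift of $\cL$ grows linearly, so the scalar maximum principle applies. With \eqref{eq:heat3} it gives
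\[
y\le C\delta(1+C\delta+y)\int_0^\infty\hat t^{\theta-1}e^{-t}dt,
\]
and hence $y\le C\delta$.

\emph{Step 2: the equation for the Hessian.} Let $\|f\|_2=1$. Differentiating \eqref{eq:flow} twice,
\begin{align*}
&(\partial_t-\cL)(f,Mf)+2\big(A(f+Bf),Mf\big)+(Mf,AMf)\\
&\qquad=R_{ff}-\nabla^3\bar u[f,f,AY]+\Tr\big((H-\bar H)B_{ff}\big)-\Tr\big((H-\bar H)B_f(H+\bar H)B_f\big)\\
&\qquad\quad-2\Tr(HB_fHM_f)-\Tr(HM_fHM_f).
\end{align*}
Put $\chi:=\|A^{1/2}M_f\|_{\HS}$. The first term on the right is at most $\delta$ in absolute value. The next three are at most $C\delta^2$, by Step 1, \eqref{eq:res} and Lemma \ref{lem:trace}. Since $B_fHM_f=(B_fW)E'(A^{1/2}M_f)$, the fifth is at most $C\delta\chi\le\chi^2+C\delta^2$. The last is at most $4\chi^2$. Therefore
\begin{equation}
\label{eq:hess}
\big|(\partial_t-\cL)(f,Mf)+2\big(A(f+Bf),Mf\big)+(Mf,AMf)\big|\le2\delta+5\chi^2.
\end{equation}

\emph{Step 3: the contact point.} Suppose that $\sigma M\preceq2\delta A^{-1}$ fails somewhere, for a sign $\sigma$. For small $a>0$, let $b$ be the least number for which
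\[
\Pi:=(b+a\|\varphi\|_2^2)A^{-1}-\sigma M\succeq0\quad\text{on }[0,t_1]\times\R^\Lambda.
\]
Then $b>2\delta$, and there are a point $(t,\varphi)$ with $t>0$ and a unit vector $f$ such that $\Pi f=0$ at that point. There we have
\[
\sigma Mf=b_*A^{-1}f,\qquad b_*:=b+a\|\varphi\|_2^2\in[2\delta,4\delta],\qquad\Pi\preceq8\delta A^{-1}.
\]
So \eqref{eq:hess} gives
\begin{equation}
\label{eq:upper}
\sigma(\partial_t-\cL)(f,Mf)\le2\delta+5\chi^2-2b_*(1-\delta)+b_*^2\le5\chi^2-\delta .
\end{equation}

To absorb $\chi^2$ we vary the null vector together with the point, as in Andrews' refinement of the tensor maximum principle \cite{And}; a related device appears in \cite{Gwo}. For any $w,\xi\in\R^\Lambda$, the function $r\mapsto(f+r\xi,\Pi(t,\varphi+rw)(f+r\xi))$ is minimal at $r=0$. Thus $(f,\Pi_{ww}f)+4(\xi,\Pi_wf)+2(\xi,\Pi\xi)\ge0$, and the choice $\xi=-A\Pi_wf/(8\delta)$ gives
\[
(f,\Pi_{ww}f)\ge\frac1{4\delta}\|A^{1/2}\Pi_wf\|_2^2 .
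\]
By the symmetry of third derivatives, $\Pi_wf=2a(\varphi,w)A^{-1}f-\sigma M_fw$. Summing over an orthonormal eigenbasis of $H$, and using $a\|\varphi\|_2^2\le2\delta$,
\[
\Tr\big(H\nabla^2(f,\Pi f)\big)\ge\frac1{8\delta}\Big(\frac{\chi^2}2-4a^2\|\varphi\|_2^2\Big)\ge\frac{\chi^2}{16\delta}-a .
\]
At the contact point we also have $\nabla(f,\Pi f)=0$ and $\partial_t(f,\Pi f)\le0$. Moreover $\cL\|\varphi\|_2^2\le C'$ everywhere, because $\nabla\bar u+Y$ is bounded; here $C'>0$ may depend on $\epsilon,L,\bar u$, but not on $a$. Consequently
\[
\sigma(\partial_t-\cL)(f,Mf)=-(\partial_t-\cL)(f,\Pi f)-a(f,A^{-1}f)\cL\|\varphi\|_2^2\ge\frac{\chi^2}{16\delta}-(1+C')a .
\]
If $\delta\le1/80$ and $a$ is small enough, this contradicts \eqref{eq:upper}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stab}]
By Lemma \ref{lem:boot} and continuity in time, the flow exists for all $t$, with $\nabla v$ uniformly bounded and $\pm\nabla^2v\preceq2\delta A^{-1}$. Drop the superscripts $\epsilon,L$. The function $\psi_t:=\frac12\|\varphi\|_2^2+\bar u+v(t)$ is uniformly convex; let $\psi_t^*$ be its Legendre transform and $\nu_t$ the image of $\gamma$ under $\nabla\psi_t^*$. By \eqref{eq:MA}, $\log(d\nu_t/d\nu)$ equals $\cF(\bar u+v)=\partial_tv$ up to a constant. Since $\partial_t\psi_t^*=-\partial_tv\circ\nabla\psi_t^*$, and $\partial_tv$ grows at most linearly,
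\[
\frac d{dt}\Big(\int\psi_t\,d\nu+\int\psi_t^*\,d\gamma\Big)=\int\partial_tv\,d\nu-\int\partial_tv\,d\nu_t=-\mathrm{KL}(\nu|\nu_t)-\mathrm{KL}(\nu_t|\nu).
\]
The bracket is nonnegative by Young's inequality, as $\gamma$ is centered. By Pinsker's inequality, $\nu_t\to\nu$ in total variation along some sequence of times. Along a subsequence, $\nabla v(t)$ converges locally uniformly to a gradient $\nabla v_\infty$ obeying the same bounds. Passing to the limit in $\int G(\nabla\psi_t)\,d\nu_t=\int G\,d\gamma$, for $G$ bounded and continuous, shows that $\Id+\nabla\bar u+\nabla v_\infty$ pushes $\nu$ forward to $\gamma$. Being the gradient of a convex function, it is the Brenier map.
\end{proof}

\section{The effective action}
\label{sec:action}
In this section $V_0$ is given by \eqref{eq:SG}, and
\[
\alpha:=\frac\beta{8\pi},\qquad\kappa:=1-\alpha,\qquad\theta:=\frac\kappa8,\qquad N:=\lceil\alpha/\theta\rceil .
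\]
Constants $C$ depend only on $\beta$ and on the exponents appearing in each statement.

\subsection{Paths and clusters}
A \emph{path} is a continuous function $h:[0,\infty)\to\R^\Lambda$. With the pairing $\langle J,h\rangle:=\int_0^\infty(J(t),h(t))dt$, define
\[
(P\varphi)(t):=p_t\varphi,\qquad P^*J=\int_0^\infty p_tJ(t)\,dt,\qquad
(\cG J)(t):=\frac12\int_0^\infty\big(p_{|t-t'|}-p_{t+t'}\big)J(t')\,dt' .
\]
We also apply $P^*$ and $\cG$ to point masses. The operator $\cG$ is symmetric, and $(\cG J)(0)=0$.

A \emph{cluster} $\omega$ consists of a size $\ell\ge\epsilon$ and finitely many charges $(\sigma_j,t_j,x_j)$, with $\sigma_j=\pm1$, $0\le t_j\le\ell^2$, $x_j\in\Lambda$ and $|x_j|\le\ell$. It is \emph{neutral} if $\sum_j\sigma_j=0$, and \emph{charged} otherwise. Its translates act on paths by
\[
\omega_{t,x}(h):=\sqrt\beta\sum_j\sigma_jh(t+t_j,x+x_j),\qquad t\ge0,\ x\in\Lambda .
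\]
For a finite signed measure $\mu$ on clusters, and $b\ge0$, put
\[
F_\mu(h):=\int\mu(d\omega)\int dx\,\cos\omega_{0,x}(h),\qquad\|\mu\|_b:=\int\hat\ell^{\,2(\alpha-b)}\,d|\mu| .
\]
These norms increase with $b$, and dominate the total variation once $b\ge\alpha$. Let $\mu_1$ be the point mass of weight $2z\epsilon^{-2\alpha}$ at the cluster of size $\epsilon$ with the single charge $(1,0,0)$. Then
\begin{equation}
\label{eq:mu1}
F_{\mu_1}(h)=V_0(h(0)),\qquad\|\mu_1\|_0=2|z| .
\end{equation}

Let $\Omega$ be the set of clusters with $\ell\le1$ and at most $N$ charges. To $\omega\in\Omega$ and $t>0$ we attach the profile and the damping factor
\[
g_{\omega,t}:=P^*\omega_{t,0}=\sqrt\beta\sum_j\sigma_jp_{t+t_j}(\cdot-x_j),\qquad
D:=\exp\Big(-\int_0^t\|g_{\omega,t'}\|_2^2\,dt'\Big),
\]
as well as the numbers
\[
\tau:=\min(t+\ell^2,1),\qquad
r:=\begin{cases}\ell&\text{if $\omega$ is neutral},\\ \sqrt\tau&\text{if $\omega$ is charged},\end{cases}\qquad
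\eta:=r^\alpha\tau^{-\alpha/2}\le1 .
\]
Primes and indices on these symbols refer to other pairs $(\omega',t')$ or $(\omega_i,t_i)$. Two clusters interact through the \emph{links}
\[
K^P(y):=\omega_{t,0}(PP^*\omega'_{t',y}),\qquad K^{\cG}(y):=\omega_{t,0}(\cG\omega'_{t',y}).
\]
To estimate them, let $\Delta:=\min_{j,k}|t+t_j-t'-t_k'|$, $d:=\min(\Delta,1)$, and
\[
w(t,t'):=\frac{e^{-|t-t'|}}{(d+\ell^2)^{\alpha/2}(d+\ell'^2)^{\alpha/2}},\qquad
\bar w(t,t'):=e^{-|t-t'|}\,d^{-\alpha/2}\big(d^{-\alpha/2}+\hat t'^{\,-\alpha/2}\big).
\]
Since $\Delta$ is the distance from $t-t'$ to a set of at most $N^2$ points, H\"older's inequality gives, uniformly in $\omega,\omega'\in\Omega$ and $t$,
\begin{equation}
\label{eq:int}
\int_0^\infty e^{-|t-t'|/2}\big(d^{-\alpha}+\hat t'^{\,-\alpha}\big)\hat t'^{\,-a}\,dt'\le C\qquad\text{for }0\le a<\kappa .
\end{equation}

\begin{lemma}
\label{lem:links}
For $\omega,\omega'\in\Omega$, $t,t'>0$ and $\rho:=\max(\tau,\tau')$:
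\begin{enumerate}[\upshape(a)]
\item $\|g_{\omega,t}\|_{(\tau)}\le C\eta e^{-t}$;
\item $Dr^{2\alpha}\le C\ell^{2\alpha}$;
\item $\|K^P\|_{(\rho)}+\max(\hat t,\hat t')\|K^P\|_\infty\le C\eta\eta'e^{-t-t'}$;
\item $\|K^{\cG}\|_{(\rho)}\le C(rr')^\alpha w(t,t')$;
\item $w\le\bar w$ and $\tau^{\alpha/2}\,w\,\tau'^{-\alpha/2}\le\bar w$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Q:=\sum_j\sigma_j$. Moving each $(t_j,x_j)$ to $(0,0)$ and using \eqref{eq:heat2},
\begin{equation}
\label{eq:mono}
\|g_{\omega,t}-\sqrt\beta Qp_t\|_{(\tau)}\le C\min\big(1,\ell\,\hat t^{-1/2}\big)e^{-t}\le C\ell\tau^{-1/2}e^{-t}.
\end{equation}
This gives (a). Part (b) is trivial if $Q=0$. If $Q\ne0$ and $\ell^2\le t\le1$, then \eqref{eq:mono} and \eqref{eq:heat1} yield
\[
\|g_{\omega,t}\|_2^2\ge\beta p_{2t}(0)-C\ell t^{-3/2}\ge\frac\alpha t-C-C\ell t^{-3/2}.
\]
Integrating, $D\le C(\ell^2/\tau)^\alpha$ for all $t$, which is (b). Part (c) follows from (a) and \eqref{eq:heat1}, because $K^P(y)=(g_{\omega,t},g_{\omega',t'}(\cdot-y))$ and $g_{\omega,t}=p_{t/2}g_{\omega,t/2}$.

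For (d), write $K^{\cG}$ as a sum over pairs of charges of the kernel
\[
\tfrac12\big(p_{|\mathsf t-\mathsf t'|}-p_{\mathsf t+\mathsf t'}\big)(\mathsf x-\mathsf x'-y),\qquad(\mathsf t,\mathsf x)=(t+t_j,x_j),\quad(\mathsf t',\mathsf x')=(t'+t_k',x_k'),
\]
with coefficients $\beta\sigma_j\sigma_k'$. Call $\omega$ thin if $r^2\le d/8$. If $\omega$ is thin and neutral, subtract from each term its value at $(\mathsf t,\mathsf x)=(t,0)$; this does not change the sum. If $\omega$ is thin and charged, subtract its value at $(0,x_j)$, which is zero; here $t+t_j\le r^2$. In both cases we get a difference over a displacement of at most $r^2$ in time and $r$ in space. Do the same for $\omega'$ if it is thin. Along all these displacements, $\mathsf t+\mathsf t'\ge|\mathsf t-\mathsf t'|\ge\Delta-d/4$. By \eqref{eq:heat2}, each difference thus gains a factor $C(r^2/d+r/\sqrt d)\le Cr/\sqrt d$, and in all cases
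\[
\|K^{\cG}\|_{(\rho)}\le Ce^{-\Delta}\min(1,r/\sqrt d)\min(1,r'/\sqrt d).
\]
Now $\Delta\ge|t-t'|-1$, and $\min(1,r/\sqrt d)\le Cr^\alpha(d+\ell^2)^{-\alpha/2}$ because $r\ge\ell$. This proves (d).

The first part of (e) is clear. For the second, note that $\tau\le\tau'+d+\ell^2$, so that $\tau^{\alpha/2}\le\tau'^{\alpha/2}+(d+\ell^2)^{\alpha/2}$, and use $\tau'\ge\hat t'$.
\end{proof}

\subsection{Trees}
Let $\mu$ be a finite signed measure on $\Omega$, and let $\cX$ be the Banach space of paths with $\sup_te^{t/2}\|h(t)\|_\infty<\infty$. The \emph{effective action} generated by $\mu$ is
\begin{equation}
\label{eq:Gamma}
\Gamma(h):=\int\mu(d\omega)\int_0^\infty dt\,D\int dx\,\big(\cos\omega_{t,x}(h)-1\big),\qquad h\in\cX .
\end{equation}
Because of the integral over $t$, the derivative $\Gamma'(h)$ is represented, in the pairing $\langle\cdot,\cdot\rangle$, by a function of time. For fixed $\epsilon$ and $L$ this function is bounded uniformly in $h$, and it is $O(e^{-t/2})$ for each $h$. Both $\Gamma$ and the map $\cG\Gamma':\cX\to\cX$ are smooth, and the derivatives of $\cG\Gamma'$ of positive order are bounded. For uniform estimates we use the norms
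\[
\|h\|_{q,a}:=\sup_{\omega\in\Omega,\ t>0}\ \hat t^{\,a}e^{t/2}\eta^{-1}\big\|x\mapsto\omega_{t,x}(h)\big\|_q .
\]
They decrease with $a$. Since $\eta\ge\epsilon^\alpha$, each $\|\cdot\|_{q,0}$ is an equivalent norm on $\cX$. Moreover
\begin{equation}
\label{eq:P}
\sup_t\|h(t)\|_q\le C\|h\|_{q,0},\qquad\|PA^af\|_{q,a}\le C\|f\|_q\quad(0\le a\le1).
\end{equation}
The first bound comes from single charges. The second follows from Lemma \ref{lem:links}(a) and \eqref{eq:heat3}, as $\omega_{t,x}(PA^af)=(g_{\omega,t/2}(\cdot-x),A^ap_{t/2}f)$.

\begin{lemma}
\label{lem:tree}
Let $1\le k\le4$, $a_i\ge0$ with $a:=\sum_ia_i<\kappa$, and $\frac1q:=\sum_i\frac1{q_i}\le1$. Uniformly in $h\in\cX$,
\begin{align}
\big\|\cG\Gamma^{(k+1)}(h)[h_1,\dots,h_k]\big\|_{q,0}&\le C\|\mu\|_0\prod_i\|h_i\|_{q_i,a_i},\label{eq:tree1}\\
\big|\Gamma^{(k)}(h)[h_1,\dots,h_k]\big|&\le C\|\mu\|_0\prod_i\|h_i\|_{q_i,a_i}\qquad\text{if }k\ge2,\ q=1.\label{eq:tree2}
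\end{align}
\end{lemma}

\begin{proof}
Normalize $\|h_i\|_{q_i,a_i}=1$ and bound the derivatives of the cosine by $1$. By H\"older's inequality, the left side of \eqref{eq:tree2} is at most $\int d|\mu|\int D\eta^2\hat t^{-a}e^{-t}dt$. Lemma \ref{lem:links}(b) gives $D\eta^2\le C\ell^{2\alpha}\hat t^{-\alpha}$, and $\alpha+a<1$.

For \eqref{eq:tree1}, apply $\omega_{t,x}$ to the path on the left. By the inequalities of Young and H\"older and Lemma \ref{lem:links}(d), the $L^q$ norm in $x$ of the result is at most
\[
C\int|\mu|(d\omega')\int dt'\,D'(rr')^\alpha\,w\,\eta'\,\hat t'^{\,-a}e^{-t'/2}.
\]
By parts (b) and (e) of that lemma, $D'(rr')^\alpha w\eta'=\eta\,D'r'^{2\alpha}\,\tau^{\alpha/2}w\tau'^{-\alpha/2}\le C\eta\,\ell'^{2\alpha}\bar w$. Then \eqref{eq:int} bounds the integral by $C\|\mu\|_0\eta e^{-t/2}$.
\end{proof}

Assume from now on that $\|\mu\|_0$ is small. By \eqref{eq:tree1} with $k=1$, $\cG\Gamma'$ is a $\frac12$-contraction in every norm $\|\cdot\|_{q,0}$. So for each $\varphi\in\R^\Lambda$ there is a unique $h=h(\varphi)\in\cX$ with
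\begin{equation}
\label{eq:h}
h=P\varphi-\cG J,\qquad J:=\Gamma'(h).
\end{equation}
It satisfies $h|_{t=0}=\varphi$. By the implicit function theorem it is smooth in $\varphi$, with bounded derivatives of every positive order. Define
\begin{equation}
\label{eq:ubar}
\bar u(\varphi):=\Gamma(h)+\tfrac12\langle J,\cG J\rangle .
\end{equation}
(This is the critical value of $\Gamma(h)+\frac12\int_0^\infty\|\dot h+Ah\|_{H^{-1}}^2dt$ over paths starting at $\varphi$, but we will not need that.) Differentiating \eqref{eq:ubar} and using \eqref{eq:h},
\begin{equation}
\label{eq:du}
\nabla\bar u=P^*J,\qquad\nabla^2\bar u=\sum_{j\ge1}(-1)^{j-1}B^{(j)},\qquad B^{(j)}:=P^*\Gamma''(\cG\Gamma'')^{j-1}P,
\end{equation}
where $\Gamma''=\Gamma''(h)$. Lemma \ref{lem:tree} and \eqref{eq:P} give $\|B^{(j)}\|_{2\to2}\le(C\|\mu\|_0)^j$. For fixed $\epsilon$ and $L$, $\nabla\bar u$ and all its derivatives are bounded.

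\begin{lemma}
\label{lem:der}
Let $1\le k\le4$, $0\le a<\kappa/k$ and $\frac1q:=\sum_i\frac1{q_i}\le1$. At every $\varphi$,
\begin{align}
\big\|\nabla^kh[A^af_1,\dots,A^af_k]\big\|_{q,a}&\le C\prod_i\|f_i\|_{q_i},\label{eq:dh}\\
\big|\nabla^k\bar u[A^af_1,\dots,A^af_k]\big|&\le C\|\mu\|_0\prod_i\|f_i\|_{q_i}\qquad\text{if }k\ge2,\ q=1.\label{eq:dku}
\end{align}
\end{lemma}

\begin{proof}
The operator $(\Id+\cG\Gamma'')^{-1}$ has norm at most $2$ for $\|\cdot\|_{q,0}$. We have $\nabla h[f]=Pf-(\Id+\cG\Gamma'')^{-1}\cG\Gamma''Pf$, so \eqref{eq:P} and \eqref{eq:tree1} give \eqref{eq:dh} for $k=1$. For $k\ge2$, the chain rule applied to \eqref{eq:h} writes $-(\Id+\cG\Gamma'')\nabla^kh$ as a sum of terms $\cG\Gamma^{(j+1)}[\nabla^{k_1}h,\dots,\nabla^{k_j}h]$, one for each partition of the $k$ directions into $j\ge2$ blocks. So \eqref{eq:dh} follows from \eqref{eq:tree1} by induction. Likewise, differentiating $\nabla\bar u[f]=\Gamma'(h)[Pf]$ writes $\nabla^k\bar u$, for $k\ge2$, as a sum of terms $\Gamma^{(j+1)}[Pf,\nabla^{k_1}h,\dots,\nabla^{k_j}h]$ with $j\ge1$. Now apply \eqref{eq:tree2}.
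\end{proof}

The next identity is the reason for the definition \eqref{eq:ubar}. It disposes exactly of both terms of \eqref{eq:MA} that contain $\nabla\bar u$.

\begin{lemma}
\label{lem:HJ}
Up to an additive constant,
\[
\Tr B^{(1)}-(A\varphi,\nabla\bar u)-\tfrac12(\nabla\bar u,A\nabla\bar u)=-F_\mu(h).
\]
\end{lemma}

\begin{proof}
We compute $\langle J,\dot h\rangle$ in two ways; all integrals converge since $J$ and $\dot h$ are $O(e^{-t/2})$. By \eqref{eq:h}, $\dot h=-PA\varphi-\partial_t\cG J$. The kernel of $\partial_t\cG$ is $\frac12Ap_{t+t'}-\frac12\operatorname{sgn}(t-t')Ap_{|t-t'|}$, whose second part is antisymmetric. With $\nabla\bar u=P^*J$ this gives
\[
\langle J,\dot h\rangle=-(A\varphi,\nabla\bar u)-\tfrac12(\nabla\bar u,A\nabla\bar u).
\]
On the other hand, \eqref{eq:Gamma} and an integration by parts give
\begin{align*}
\langle J,\dot h\rangle&=\int\mu(d\omega)\int dx\int_0^\infty D\,\partial_t\cos\omega_{t,x}(h)\,dt\\
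&=\mathrm{const}-F_\mu(h)+\int\mu(d\omega)\int dx\int_0^\infty D\,\|g_{\omega,t}\|_2^2\cos\omega_{t,x}(h)\,dt .
\end{align*}
The boundary term at $t=\infty$ is independent of $\varphi$ because $h(t)\to0$. The last integral is $-\Tr(P^*\Gamma''P)=-\Tr B^{(1)}$.
\end{proof}

\subsection{Loops}
By \eqref{eq:du} we have the absolutely convergent expansion
\begin{equation}
\label{eq:logdet}
\log\det(\Id+\nabla^2\bar u)=\Tr B^{(1)}+\sum_{k\ge2}(-1)^{k-1}\sum_{n\ge1}\frac1n\sum_{j_1+\dots+j_n=k}\Tr\big(B^{(j_1)}\cdots B^{(j_n)}\big).
\end{equation}
The term of order $k$ contains $2^{k-1}$ traces. Each of them is a cycle through $k$ copies of $\Gamma''$, and equals
\begin{equation}
\label{eq:cycle}
(-1)^k\int\prod_{i=1}^k\mu(d\omega_i)\,D_i\,dt_i\int dy_2\cdots dy_k\prod_{i\in\Z/k\Z}K_i(y_{i+1}-y_i)\int dx\prod_{i=1}^k\cos(\omega_i)_{t_i,x+y_i}(h).
\end{equation}
Here $y_1=0$, each $K_i$ is the link $K^P$ or $K^{\cG}$ between $(\omega_i,t_i)$ and $(\omega_{i+1},t_{i+1})$, and \emph{at least one link is of type $P$}. The product of cosines is the average, over $2^k$ choices of signs, of $\cos(\omega_*)_{0,x}(h)$. The cluster $\omega_*$ is the union of the $\omega_i$, each translated by $(t_i,y_i)$ and with its charges multiplied by the chosen sign. We give it the size
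\[
\ell_*:=\max_i\big(\ell_i+\sqrt{t_i}+|y_i|\big).
\]
Pushing the integration forward to $\omega_*$, we see that the term of order $k$ in \eqref{eq:logdet} is $F_{\cN_k(\mu,\dots,\mu)}(h)$. Here $\cN_k$ is a $k$-linear map, independent of $h$, from measures on $\Omega$ to measures on clusters. It improves the norm, which expresses the subcriticality of the model.

\begin{lemma}
\label{lem:loop}
For $k\ge2$, $b_i\ge0$ and measures $\zeta_i$ on $\Omega$, with $C$ depending only on $\beta$,
\[
\|\cN_k(\zeta_1,\dots,\zeta_k)\|_{b_1+\dots+b_k+k\theta}\le C^k\prod_i\|\zeta_i\|_{b_i}.
\]
\end{lemma}

\begin{proof}
Since $\hat\ell_*\ge\ell_i$ and $\hat\ell_*^{\,2}\ge\hat t_i$, it suffices to show, for a fixed cycle and fixed $\omega_i\in\Omega$, that
\begin{equation}
\label{eq:goal}
\int\prod_iD_i\,\hat t_i^{-\theta}dt_i\int dy_2\cdots dy_k\ \hat\ell_*^{\,2\alpha}\prod_i|K_i(y_{i+1}-y_i)|\le C^k\prod_i\ell_i^{2\alpha}.
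\end{equation}

\emph{Step 1: space.} Let $\tau_*:=\max_i\tau_i$, and let $t_*$ be the largest $\hat t_i$ among the endpoints of $P$-links. Take a $P$-link with an endpoint that realizes $t_*$, and bound it in $L^\infty$. The increments $e_i:=y_{i+1}-y_i$ along the other $k-1$ links are then free variables. As $\hat\ell_*\le2\sqrt{\tau_*}+\sum_i\min(|e_i|,1)$,
\[
\hat\ell_*^{\,2\alpha}\le\tau_*^\alpha\Big(1+\frac{\hat\ell_*^{\,2}}{\tau_*}\Big)\le5k\,\tau_*^\alpha\prod_i\Big(1+\frac{\min(|e_i|,1)^2}{\tau_*}\Big).
\]
So those links are integrated in the norm $\|\cdot\|_{(\tau_*)}$, and Lemma \ref{lem:links}(c),(d) apply. Each vertex receives $r_i^\alpha$ from both of its links, and $D_ir_i^{2\alpha}\le C\ell_i^{2\alpha}$. Since $\tau_*^\alpha\le\sum_m\tau_m^\alpha$, \eqref{eq:goal} is reduced to showing that, for each vertex $m$,
\begin{equation}
\label{eq:time}
\int\prod_i\hat t_i^{-\theta}dt_i\ \frac{\tau_m^\alpha}{t_*}\prod_{P\text{-links}}(\tau_i\tau_{i+1})^{-\alpha/2}e^{-t_i-t_{i+1}}\prod_{\cG\text{-links}}w(t_i,t_{i+1})\le C^k .
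\end{equation}

\emph{Step 2: time.} The kernel $\hat t^{-2\theta}\bar w(t,t')\hat t'^{\,-2\theta}$ defines an operator of norm at most $C$ on $L^2(0,\infty)$. To see this, write it as
\[
e^{-|t-t'|}\cdot\big[(d^{-\alpha/2}+\hat t'^{\,-\alpha/2})\hat t'^{\,-2\theta}\big]\cdot\big[d^{-\alpha/2}\hat t^{-2\theta}\big].
\]
By \eqref{eq:int} with $a=4\theta<\kappa$, the square of the first bracket has a bounded integral against $e^{-|t-t'|}dt'$, and that of the second against $e^{-|t-t'|}dt$. The Cauchy-Schwarz inequality gives the claim.

Deleting the $P$-links breaks the cycle into chains of $\cG$-links. In \eqref{eq:time}, each of the two ends of a chain carries a factor $\tau^{-\alpha/2}e^{-t}$; a chain may be a single vertex, which then carries both. Consider a chain that does not contain $m$. Since $w\le\bar w$ and $\hat t^{-\alpha/2-2\theta}e^{-t}\in L^2$, its integral is at most $C$ to the power of its number of vertices, even if every vertex is given the weight $\hat t^{-4\theta}$ in place of $\hat t^{-\theta}$.

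Let $i$ and $j$ be the ends of the chain containing $m$. Applying Lemma \ref{lem:links}(e) to each link from $i$ to $m$ and from $j$ to $m$, and telescoping,
\[
\tau_m^\alpha(\tau_i\tau_j)^{-\alpha/2}\prod w\le\prod\bar w,
\]
where the first argument of each $\bar w$ is the vertex nearer to $m$. If $i\ne j$, use $t_*^{-1}\le(\hat t_i\hat t_j)^{-1/2}$. Each end then carries $\hat t^{-1/2-\theta}e^{-t}$. This is the product of $\hat t^{-1/2+\theta}e^{-t}\in L^2$ and a factor $\hat t^{-2\theta}$, which the adjacent link absorbs, so the chain obeys the same bound as the others. If $i=j=m$, then there is another chain because $k\ge2$. Let $l$ be one of its ends, and use $t_*^{-1}\le\hat t_m^{-1+2\theta}\hat t_l^{-2\theta}$. The vertex $m$ contributes $\int\hat t^{-1+\theta}e^{-2t}dt<\infty$, and the vertex $l$ has the admissible weight $\hat t^{-3\theta}$. This proves \eqref{eq:time}.
\end{proof}

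Combining \eqref{eq:MA}, \eqref{eq:mu1}, Lemma \ref{lem:HJ} and \eqref{eq:logdet}, we arrive at the exact formula
\begin{equation}
\label{eq:exact}
\cF(\bar u)=\mathrm{const}+F_{\mu_1}(h)-F_\mu(h)+\sum_{k\ge2}F_{\cN_k(\mu,\dots,\mu)}(h),\qquad h=h(\varphi).
\end{equation}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{thm:ren}]
We cancel the terms of \eqref{eq:exact} up to order $N$ in $z$. For $n\ge2$ define recursively
\[
\lambda_n:=\sum_{k\ge2}\ \sum_{n_1+\dots+n_k=n}\cN_k(\mu_{n_1},\dots,\mu_{n_k}),\qquad
\mu_n:=\begin{cases}\mathbf 1_{\{\ell\le1\}}\lambda_n&\text{if }n\le N,\\0&\text{if }n>N.\end{cases}
\]
The measure $\lambda_n$ lives on clusters with $n$ charges, so $\mu_n$ lives on $\Omega$. By \eqref{eq:mu1} and Lemma \ref{lem:loop}, a finite induction gives $\|\mu_n\|_{(n-1)\theta}\le(C|z|)^n$ for $n\le N$. As $n$ has $2^{n-1}$ compositions, one more application gives, with a larger $C$,
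\[
\|\lambda_n\|_{n\theta}\le(C|z|)^n\qquad\text{for all }n\ge2 .
\]
Let $\mu:=\mu_1+\dots+\mu_N$, so that $\|\mu\|_0\le C|z|$, and define $\bar u$ by \eqref{eq:ubar}. Then \eqref{eq:dku} with $a=\theta$ is \eqref{eq:A1} with $\delta=C|z|$, and \eqref{eq:dku} with $k=2$, $a=s/2$ is the asserted bound on $A^{s/2}\nabla^2\bar uA^{s/2}$.

It remains to estimate $R=\cF(\bar u)$. By multilinearity and absolute convergence, \eqref{eq:exact} becomes
\[
R=\mathrm{const}+\sum_{n\ge2}F_{\lambda_n-\mu_n}(h).
\]
The total variation of $\lambda_n-\mu_n$ is at most $\|\lambda_n\|_{n\theta}\le(C|z|)^n$: for $n\le N$ this measure lives on $\{\ell>1\}$, and for $n>N$ we have $n\theta\ge\alpha$. For any cluster $\omega$ with $n$ charges, let $G(\varphi):=\int\cos\omega_{0,x}(h(\varphi))\,dx$. By \eqref{eq:P} and \eqref{eq:dh} with $a=0$,
\begin{align*}
|\nabla G[f]|&\le Cn\,\|\nabla h[f]\|_{1,0}\le Cn\|f\|_1,\\
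|\nabla^2G[f,f]|&\le Cn^2\,\|\nabla h[f]\|_{2,0}^2+Cn\,\|\nabla^2h[f,f]\|_{1,0}\le Cn^2\|f\|_2^2 .
\end{align*}
Summing over $n$ gives $\|\nabla R\|_\infty+\|\nabla^2R\|_{2\to2}\le Cz^2$ for small $|z|$, and hence \eqref{eq:A2}. For fixed $\epsilon$ and $L$, $G$ and each of its derivatives is bounded by a polynomial in $n$, so $R$ and all its derivatives are bounded.
\end{proof}

\begin{proof}[Proof of the main theorem]
The case $z=0$ is trivial. Otherwise, by Theorems \ref{thm:stab} and \ref{thm:ren}, the Brenier map from $\nu^{\epsilon,L}$ to $\gamma^{\epsilon,L}$ is $\Id+\nabla u$ with $u=\bar u+v$. Since $s<1$, we have $\|A^{s/2}\nabla^2uA^{s/2}\|_{2\to2}\le C|z|$, which is \eqref{eq:main} for $U=\nabla u$. If $C|z|\le\frac12$, then $\nabla u$ is a $\frac12$-contraction of $H^{-s}$. So $\Id+\nabla u$ is a homeomorphism, and its inverse $T^{\epsilon,L}$ is $2$-Lipschitz on $H^{-s}$. Finally, $T^{\epsilon,L}-\Id=-\nabla u\circ T^{\epsilon,L}$ satisfies \eqref{eq:main} with twice the constant. The bound on the symmetric matrix $\nabla T^{\epsilon,L}$ follows because $A\succeq\Id$.
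\end{proof}

\section{The continuum transport map}
\label{sec:cont}
Choose an orthonormal basis of $\R^\Lambda$ made of multiples of $\cos(k\cdot x)$ and $\sin(k\cdot x)$, with $k\in\frac{2\pi}L\Z^2\cap[-\frac\pi\epsilon,\frac\pi\epsilon]^2$. Sending each basis vector to the corresponding normalized function on $\mathbb T_L^2$ identifies $\R^\Lambda$ isometrically with a subspace of $L^2(\mathbb T^2_L)$. For exponents in $[-1,1]$, the lattice and continuum Sobolev norms are equivalent uniformly in $\epsilon$ and $L$. Using the same Gaussian Fourier coefficients for all $\epsilon$, we get free fields $X_\epsilon\sim\gamma^{\epsilon,L}$ and $X_0\sim\gamma^L$ with $\EE\|X_\epsilon-X_0\|_{H^{-s}}^2\to0$ for $s>0$.

\begin{proof}[Proof of Theorem \ref{thm:cont}]
Write $(T^{\epsilon,L})^{-1}=\Id+U_\epsilon$, where $U_\epsilon=\nabla u_\epsilon$ and $u_\epsilon(0)=0$. Both measures are even, so $U_\epsilon$ is odd by uniqueness of the Brenier map, and $U_\epsilon(0)=0$. Extend $u_\epsilon$ and $U_\epsilon$ to $H^{-s}$ by composing with the Fourier projection onto $\R^\Lambda$.

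Apply the main theorem with an exponent $s'\in(s,1-\frac\beta{8\pi})$. The maps $U_\epsilon:H^{-s}\to H^{s'}$ are $C|z|$-Lipschitz, and we may assume $C|z|\le\frac12$. The embedding $H^{s'}\subset H^s$ is compact and $H^{-s}$ is separable. Hence every sequence $\epsilon\downarrow0$ has a subsequence along which $U_\epsilon$ converges pointwise to a $C|z|$-Lipschitz map $U:H^{-s}\to H^s$. The inverses $(\Id+U_\epsilon)^{-1}$ are $2$-Lipschitz on $H^{-s}$, extend $T^{\epsilon,L}$, and converge pointwise to $T:=(\Id+U)^{-1}$. It follows that $T^{\epsilon,L}(X_\epsilon)\to T(X_0)$ in probability in $H^{-s}$. This proves relative compactness, and shows that every limit point $\nu^L$ is the image of $\gamma^L$ under such a map $T$. The bounds \eqref{eq:main} hold for $U$ and for $T-\Id=-U\circ T$. In particular $\EE\|X_0-T(X_0)\|_2^2\le Cz^2\,\EE\|X_0\|_{H^{-s}}^2<\infty$.

Along the same subsequence, $u_\epsilon$ converges pointwise to a function $u$ with $u(0)=0$ and
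\[
|u(y)-u(y_0)-(U(y_0),y-y_0)|\le\tfrac14\|y-y_0\|_{H^{-s}}^2\qquad\text{for all }y,y_0\in H^{-s}.
\]
Taking $y_0=0$ shows that $u$ is $\nu^L$-integrable. Now let $x,y\in H^{-s}$ with $x-y\in L^2$, and put $y_0:=T(x)$, so that $x-y_0=U(y_0)$. Expanding the square,
\begin{align*}
&\|x-y\|_2^2+2u(y)-\|x-y_0\|_2^2-2u(y_0)\\
&\qquad=\|y-y_0\|_2^2+2\big[u(y)-u(y_0)-(U(y_0),y-y_0)\big]\ge\tfrac12\|y-y_0\|_2^2 .
\end{align*}
Let $(X,Y)$ be a coupling of $\gamma^L$ and $\nu^L$. If its cost is infinite there is nothing to prove. Otherwise put $(x,y)=(X,Y)$ and take expectations. The terms in $u$ cancel, since $Y$ and $T(X)$ have the same law, and we obtain \eqref{eq:opt}.
\end{proof}

\end{document}
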